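# Log canonical singularities are perfectoid pure for all large primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be of finite type over $\mathbb Z$. If $X_{\mathbb Q}$ is log canonical (resp. Du Bois), we prove that $X$ is perfectoid pure (resp. perfectoid injective) in every sufficiently large residue characteristic. We also prove that, for $p\gg0$, mixed characteristic test ideals equal multiplier ideals for all exponents simultaneously, and that smooth Fano schemes of relative dimension $n$ over $W(k)$ are globally $+$-regular for $p\ge n+2$.

## 1. Introduction

A Noetherian local ring $(R,\mathfrak m)$ with $p\in\mathfrak m$ is *perfectoid pure* if it has a pure map to a perfectoid ring. It is *perfectoid injective* if some map to a perfectoid ring is injective on all $H^j_{\mathfrak m}$. These notions are due to Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek. They proved that, after inverting $p$, the first implies log canonicity for normal $\mathbb Q$-Gorenstein rings, and the second implies the Du Bois property for rings essentially of finite type over a DVR [B+1, Theorem C]. We prove the converse for large primes.

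**Theorem A.** *Let $X$ be a scheme of finite type over $\mathbb Z$. For all $p\gg0$, the following hold at every closed point $x\in X$ of residue characteristic $p$.*

1. *If $X_{\mathbb Q}$ is Du Bois, then $\mathcal O_{X,x}$ is perfectoid injective.*
2. *If $X_{\mathbb Q}$ is normal and $(X_{\mathbb Q},\Delta)$ is log canonical for some $\mathbb Q$-divisor $\Delta\ge0$, then $\mathcal O_{X,x}$ is perfectoid pure.*

The singularities need not be isolated, Cohen–Macaulay or $\mathbb Q$-Gorenstein. For a complex variety, one applies the theorem to the total space of a model over a finitely generated ring.

Next, let $\tau$ be the mixed characteristic test ideal of [B+2], and let $\mathcal J$ be the multiplier ideal.

**Theorem B.** *Let $X$ be normal, flat and of finite type over $\mathbb Z$. Let $\Delta\ge0$ be a $\mathbb Q$-divisor with $K_X+\Delta$ $\mathbb Q$-Cartier, and let $\mathfrak a$ be an ideal that is nonzero on each component. For all $p\gg0$,*
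$$\tau(X_{\mathbb Z_p},\Delta,\mathfrak a^t)=\mathcal J(X_{\mathbb Z_p},\Delta,\mathfrak a^t)\qquad\text{for every }t\in\mathbb Q_{\ge0}.$$
*In particular, if $0\neq f\in\mathbb Z[x_1,\dots,x_n]$ and $f(0)=0$, then the plus-pure threshold of $f$ in $\mathbb Z_p[[x_1,\dots,x_n]]$ equals $\operatorname{lct}_0(f)$ for all $p\gg0$.*

Theorem B follows from an effective result. Throughout, $W=W(k)$ for a perfect field $k$ of characteristic $p$, and alterations are normal and integral.

**Theorem C.** *Let $Y$ be an integral smooth $W$-scheme of relative dimension $n\le p-2$, projective over an affine $W$-scheme of finite type. Let $H$ be an ample $\mathbb Q$-divisor whose fractional part is supported on a relative simple normal crossings (snc) divisor. Let $0\le\epsilon<1-\frac n{p-1}$ be rational. Then for every alteration $f:Y'\to Y$, the trace map*
$$H^0\big(Y',K_{Y'}+\lceil f^*(H-\epsilon\operatorname{div}p)\rceil\big)\longrightarrow H^0(Y,K_Y+\lceil H\rceil)$$
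*is surjective.*

**Corollary D.**

1. *Let $Y$ be smooth and projective over $W$ of relative dimension $n\le p-2$. Let $\Delta\ge0$ have relative snc support, with $\lfloor\Delta\rfloor=0$ and $-(K_Y+\Delta)$ ample. Then $(Y,\Delta)$ is globally $+$-regular.*
2. *Let $S$ be smooth and of finite type over $\mathbb Z$, and let $Y\to S$ be a smooth projective family of varieties with torsion canonical bundle. Then $Y\times_S\operatorname{Spec}\mathcal O_{S,s}$ is perfectoid split for all closed points $s$ of a dense open subset of $S$.*
3. *For every $p\gg0$, there is a local ring that is lim-perfectoid pure (that is, $R\to R_{\rm perfd}$ is pure) but not perfectoid pure.*

Part (2) proves [Yo, Conjecture 1.2] for projective families. Part (3) disproves the expectation, stated in the introduction of [B+1], that these two notions of purity agree.

### Previous results

The characteristic $p$ analogues of Theorems A and B fail for infinitely many primes, because of supersingular reduction. Their versions for a dense set of primes are known in general only under the weak ordinarity conjecture [MS, Tak, BST]. See [U] for a recent unconditional special case. We make no claim about these characteristic $p$ conjectures.

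To my knowledge, the best previous results in mixed characteristic are the following.

* Complete intersections with $F$-pure reduction are perfectoid pure [B+1, Theorem B]. Without any ordinarity assumption, Yoshikawa [Yo] proved perfectoid purity for cones over smooth Calabi–Yau hypersurfaces of dimension $n<p$ and degree prime to $p$.
* For a *fixed* $t$, the equality in Theorem B follows from the characteristic $p$ comparison theorems (see [HY]) and restriction to the special fibre. The bound on $p$ then depends on $t$, so this does not determine thresholds. Yamaguchi [Ya] obtained results for diagonal hypersurfaces, including $\operatorname{ppt}(x^a+y^b)=\frac1a+\frac1b$ for $a,b\ge2$.
* Yoshikawa [Yo] proved global $+$-regularity for smooth Fano hypersurfaces when $p\ge n$ and $p$ does not divide the degree. In that case his bound is slightly better than ours. Del Pezzo surfaces are treated in [On], and lim-perfectoid splitting of weak del Pezzo surfaces in [BD].

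### The method

The key idea comes from [Yo]. For a Calabi–Yau hypersurface of dimension $n$, Yoshikawa shows that the $e$-th Frobenius step loses $p$-adic valuation at most $n/p^e$. The total loss is at most $\sum_e n/p^e=n/(p-1)$, and an unramified base cannot see a loss smaller than $1$.

Proposition 2.2 is a coordinate-free form of this estimate, valid for every smooth scheme. It combines [BMS] with the antisymmetrization of Deligne–Illusie [DI]. We apply it on a hyperresolution. The main work is then to pass from the derived object $R_{\rm perfd}$ to an actual perfectoid ring, which we do using the decomposition theorem and Hodge–Tate weights.

We use the Bhatt–Lurie Riemann–Hilbert functor as a black box, in the form stated in [Bh, B+2]. The use of injections of perverse sheaves follows those papers. The proof of Theorem C adapts the topological proof of Kodaira vanishing of Kollár and Esnault–Viehweg.

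## 2. Tools

Let $C$ be a completed algebraic closure of $W[1/p]$, with valuation ring $\mathfrak o$ and $v(p)=1$. Put $G=\operatorname{Gal}(\overline{W[1/p]}/W[1/p])$ and $\varpi=\zeta_p-1$, so that $v(\varpi)=1/(p-1)$.

We regard $\mathfrak o$-modules and complexes as objects of the almost category. An almost map becomes an honest map after multiplication by any element of positive valuation.

**Lemma 2.1.** *Let $\xi$ be an element of a $W$-module $M$. If $c(\xi\otimes1)\in M\otimes_W\mathfrak o$ is almost zero for some $c\in\mathfrak o$ with $v(c)<1$, then $\xi=0$.*

*Proof.* After increasing $v(c)$ slightly, we have $\xi\otimes c=0$. The map $W\to\mathfrak o$, $1\mapsto c$, has torsion-free cokernel, so it is pure. ∎

### The Riemann–Hilbert functor

Let $X$ be of finite type over $\mathfrak o$, and let $\mathcal X$ be the adic generic fibre of its $p$-adic completion. For $L\in D^b_c(X_C,\mathbb Z_p)$, put
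$$\mathrm{RH}(X,L)=R\varprojlim_r R\Gamma(\mathcal X_{\text{ét}},L\otimes^{\mathbf L}\mathcal O^+/p^r).$$
These are the global sections of the Bhatt–Lurie functor. For a $W$-scheme, we first base change to $\mathfrak o$. We use the following facts ([Bh, Theorem 3.4 and Corollary 3.9], [B+2, Theorem 4.2]).

* **(RH1)** $\mathrm{RH}(X,\mathbb Z_p)=R\Gamma(\mathcal X_{\text{proét}},\widehat{\mathcal O}^+)$. For $X=\operatorname{Spec}R$ over $\mathfrak o$, this is $R_{\rm perfd}$.
* **(RH2)** For $f:Y\to X$ proper, $\mathrm{RH}(X,Rf_*L)=\mathrm{RH}(Y,L)$.
* **(RH3)** Let $X=\operatorname{Spec}R$ be flat and of finite type over $W$, and let $\mathfrak m\ni p$ be a maximal ideal. If $L\otimes^{\mathbf L}\mathbb F_p$ lies in perverse degrees $\ge0$, then $H^j_{\mathfrak m}(\mathrm{RH}(X,L)/p)=0$ for $j<0$.

On $D^b_c(X_C,\mathbb Z_p)$ we use the perverse t-structure $p^+$ of [BBD, §3.3]. Its part $D^{\ge0}$ consists of the objects $L$ in (RH3). Write ${}^pH^j$ for its cohomology, and put
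$$h^j(L)=H^{j+1}_{\mathfrak m}(\mathrm{RH}(X,L)).$$
These modules are $p$-power torsion, so (RH3) gives
$$h^j(L)=0\qquad\text{for }L\in D^{\ge a}\text{ and }j<a.\tag{2.1}$$
Hence $h:=h^0$ is left exact on perverse sheaves, and there is a natural edge map
$$\mathrm{ed}:h^j(L)\to h^j({}^p\tau^{\ge j}L)=h({}^pH^jL).$$

### The basic estimate

Let $Y$ be smooth over $W$, and let $\mathfrak Y$ be the $p$-adic completion of $Y_{\mathfrak o}$. Put $\mathcal P_Y=R\nu_*\widehat{\mathcal O}^+$, where $\nu:\mathcal Y_{\text{proét}}\to\mathfrak Y$ is the projection. Let $\iota:\mathcal O_{\mathfrak Y}\to\mathcal P_Y$ be the unit. We write $\{i\}$ for the Breuil–Kisin twist, which becomes the Tate twist after inverting $p$.

**Proposition 2.2.** *Fix $n<p$. For $Y$ smooth over $W$ of relative dimension at most $n$, there are $\mathcal O_{\mathfrak Y}$-linear maps*
$$\beta:\bigoplus_{i=0}^n\Omega^i_{\mathfrak Y/\mathfrak o}\{-i\}[-i]\ \rightleftarrows\ \mathcal P_Y:\gamma$$
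*in the almost derived category, with $\beta\gamma=\varpi^n$ and $\gamma\beta=\varpi^n$. Both are natural in $Y$. The map $\beta$ is $G$-equivariant, and its component $\beta_0$ is $\iota$.*

*In particular, $V=\mathrm{pr}_0\circ\gamma:\mathcal P_Y\to\mathcal O_{\mathfrak Y}$ is natural in $Y$ and satisfies $V\iota=\varpi^n$.*

*Proof.* Let $\widetilde\Omega=L\eta_\varpi\mathcal P_Y$, a commutative algebra in the derived category. By [BMS, Theorem 8.3, Corollary 8.13, Proposition 8.15], there are natural identifications
$$H^i(\widetilde\Omega)=\textstyle\bigwedge^iH^1(\widetilde\Omega)=\Omega^i_{\mathfrak Y/\mathfrak o}\{-i\},\qquad \tau^{\le1}\widetilde\Omega=\widehat L_{\mathfrak Y/\mathbb Z_p}\{-1\}[-1].$$
Since $\widehat L_{W/\mathbb Z_p}=0$, the projection $\mathfrak Y\to Y$ gives a natural equivariant section of $\widehat L_{\mathfrak Y/\mathbb Z_p}\to\Omega^1_{\mathfrak Y/\mathfrak o}$. This yields a map $\Omega^1\{-1\}[-1]\to\widetilde\Omega$.

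Take its $i$-fold product and precompose with the antisymmetrizer $\Omega^i\to(\Omega^1)^{\otimes i}$ divided by $i!$. This is allowed because $i<p$. The sum over $i$ is a natural equivariant isomorphism $\bigoplus_i\Omega^i\{-i\}[-i]\simeq\widetilde\Omega$.

The sheaf $H^0(\mathcal P_Y)$ is torsion-free. The complex $\mathcal P_Y$ is almost concentrated in degrees $[0,n]$, since it is locally almost computed by the continuous cohomology of $\mathbb Z_p^d$ with $d\le n$. Now [BMS, Lemma 6.9] gives natural maps $\widetilde\Omega\to\tau^{\le n}\mathcal P_Y\to\widetilde\Omega$ whose composites in both orders are $\varpi^n$. ∎

## 3. The Du Bois complex and a perfectoid cover

Let $\Lambda=\mathbb Z[1/m]$, where $m$ may be replaced by a multiple finitely many times. Let $A=\Lambda[t_1^{\pm1},\dots,t_N^{\pm1}]$ and $T=\operatorname{Spec}A$. Let $R$ be a finite $A$-algebra, $X=\operatorname{Spec}R$ and $n=\dim X_{\mathbb Q}$.

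Choose a cubical hyperresolution of $X_{\mathbb Q}$ [GNPP, Exposé I] and spread it out. We obtain an augmented semisimplicial scheme $Y_\bullet\to X$. Its terms $Y_0,\dots,Y_n$ are projective over $X$, and $Y_a$ is smooth over $\Lambda$ of relative dimension at most $n-a$. It satisfies cohomological descent in characteristic zero. Put
$$\underline R=R\Gamma(Y_\bullet,\mathcal O).$$
This is a bounded complex with finitely generated cohomology, and $\underline R\otimes\mathbb Q$ is the Du Bois complex $\underline\Omega^0_{X_{\mathbb Q}}$.

**Theorem 3.1.** *For all $p\gg0$ there is a perfectoid $R$-algebra $B$ such that, for all $j$ and all maximal ideals $\mathfrak m\ni p$ of $A$,*
$$\ker\big(H^j_{\mathfrak m}(R)\to H^j_{\mathfrak m}(B)\big)\subseteq\ker\big(H^j_{\mathfrak m}(R)\to H^j_{\mathfrak m}(\underline R)\big).$$

### Choice of primes

We take $W=\mathbb Z_p$. Let $\pi_a:Y_a\to T$ be the structure map. Let $\mathcal K$ be the direct image on $T_C$ of the constant sheaf $\mathbb Z_p$ on $X_C$.

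By descent, $\mathcal K$ has a finite decreasing filtration with $\mathrm{gr}^a\mathcal K=R\pi_{a*}\mathbb Z_p[-a]$. It gives a spectral sequence of perverse sheaves
$$E_1^{a,b}={}^pH^b(R\pi_{a*}\mathbb Z_p)\Longrightarrow{}^pH^{a+b}(\mathcal K).\tag{3.1}$$

**Lemma 3.2.** *For all $p\gg0$, the following hold.*

* (a) *For each connected component $Y$ of each $(Y_a)_{\mathbb Q_p}$, the direct image of $\mathbb Z_p$ on $T_{\mathbb Q_p}$ is the direct sum of its shifted perverse cohomology sheaves.*
* (b) *The sequence (3.1) degenerates at $E_2$, and each surjection $E_1^{a-1,b}\to\operatorname{im}d_1$ splits.*
* (c) *All the modules $\operatorname{Ext}^q_A(R\Gamma(Y_a,\Omega^i_{Y_a/\Lambda}),A)$ are $p$-torsion-free.*

*Proof.* Part (c) concerns finitely many finitely generated modules, so it is clear.

For the rest, consider the corresponding complexes with $\mathbb Z$-coefficients on $T(\mathbb C)$. After tensoring with $\mathbb Q$, three facts hold by [BBD, §§5.4, 6.2]:

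* relative hard Lefschetz holds for each component of $Y_a$;
* the $E_1^{a,b}$ are semisimple, so the surjections in (b) split;
* the spectral sequence degenerates at $E_2$, because $E_1^{a,b}$ is pure of weight $b$.

The category of perverse $\mathbb Z$-sheaves is Noetherian, and its Hom groups commute with $\otimes\,\mathbb Q$. Only finitely many objects and maps are involved. So after inverting one integer, all the perverse sheaves, kernels and cokernels involved are torsion-free, and hard Lefschetz, the splittings and the degeneration hold integrally.

Extend scalars to $\mathbb Z_p$ and compare with étale sheaves. On torsion-free objects, $p^+$ agrees with the usual perversity. This proves (b).

The relatively ample class is defined over $\mathbb Q_p$, and hard Lefschetz can be checked geometrically. Deligne's splitting criterion [De], applied on $T_{\mathbb Q_p}$, therefore gives (a). ∎

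Fix such a prime with $p-1>2n(n+1)$, and base change everything to $\mathbb Z_p$. Fix $\mathfrak m$, and form $h^j$ on $T$. For a complex $M$ of $A$-modules, write
$$\ell^j(M)=H^{j+1}_{\mathfrak m}(M)\otimes_{\mathbb Z_p}\mathfrak o .$$

### The retraction descends through the edge map

Let $\pi:Y\to T$ be a connected component of some $Y_a$, and put $\mathcal K_Y=R\pi_*\mathbb Z_p$. By (RH2), Proposition 2.2 gives maps $\iota$ and $V$ between $\ell^b(R\Gamma(Y,\mathcal O))$ and $h^b(\mathcal K_Y)$.

**Lemma 3.3.** *The map $\mathrm{ed}:h^b(\mathcal K_Y)\to h({}^pH^b\mathcal K_Y)$ is surjective, and $\varpi^nV$ vanishes on its kernel.*

*Proof.* Fix a decomposition as in Lemma 3.2(a). It gives surjectivity at once.

Let $e$ be the projector onto $\bigoplus_{j<b}{}^pH^j(\mathcal K_Y)[-j]$. It acts $G$-equivariantly on $\mathrm{RH}(T,\mathcal K_Y)$, because it is defined over $\mathbb Q_p$. By (2.1), $\ker(\mathrm{ed})=e\,h^b(\mathcal K_Y)$.

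Put $A_{\mathfrak o}=\mathfrak o\langle t_1^{\pm1},\dots,t_N^{\pm1}\rangle$, which is flat over $A$, and $A_C=A_{\mathfrak o}[1/p]$. Consider the perfect complexes and maps
$$P_i=R\Gamma(Y,\Omega^i)\otimes_AA_{\mathfrak o}\{-i\}[-i],\qquad u_i=Ve\beta_i:P_i\to P_0 .$$
If $z=ez$, then $\varpi^nVz=Ve\beta(\gamma z)$. So it suffices to show that every $u_i$ is zero on $H^{b+1}_{\mathfrak m}$.

*Step 1: reduction to characteristic zero.* Let $\mathcal E_i=\operatorname{Ext}^{N-b}_{A_{\mathfrak o}}(P_i,A_{\mathfrak o})$. By local duality over $A$ and flat base change, the Yoneda pairing gives
$$H^{b+1}_{\mathfrak m}(P_i)=\operatorname{Hom}_{A_{\mathfrak o}}\big(\mathcal E_i,H^{N+1}_{\mathfrak m}(A_{\mathfrak o})\big).$$
This is compatible with all $A_{\mathfrak o}$-linear maps between the $P_i$. So it suffices to show that $u_i^*:\mathcal E_0\to\mathcal E_i$ vanishes. By Lemma 3.2(c), $\mathcal E_i$ is $p$-torsion-free, so we may invert $p$. We do this for the rest of the proof. Then $\beta$ is an equivariant isomorphism, and $u_i=\varpi^n\,\mathrm{pr}_0\,\beta^{-1}e\beta_i$.

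*Step 2: the case $i>0$.* For a finitely generated $A$-module $M$, the module $M\otimes_AA_C$ is the completed tensor product of a $\mathbb Q_p$-Banach space with $C$. Tate's theorem says that $C(r)^G=0$ for $r\ne0$ [Tat]. Using an orthonormal basis, we get $(M\otimes_AA_C(r))^G=0$.

Hence every equivariant $A_C$-linear map $M\otimes A_C(r)\to M'\otimes A_C(r')$ with $r\ne r'$ is zero. This gives $u_i^*=0$ for $i>0$. It also shows that $\beta^{-1}e\beta$ preserves each summand $H^*(P_i)$. Therefore
$$\iota(u_0s)=\varpi^ne\,\iota(s)\qquad\text{for }s\in H^*(P_0).\tag{3.2}$$

*Step 3: the case $i=0$.* Let $Z=\pi(Y_{\mathbb Q_p})$, $w=\dim Z$ and $d=\dim Y_{\mathbb Q_p}$. Choose $g\in A[1/p]$, nonzero on $Z$, such that $Z_g$ is smooth and $Y_g\to Z_g$ is smooth. We may also assume that all $R^j\pi_*\mathcal O$ are locally free on $Z_g$ and commute with base change.

By Grothendieck duality, $\mathcal E_0=H^{d-b}(Y,\omega_Y)\otimes_AA_C$. By Kollár's theorem [Ko, Theorem 2.1], $R^{d-b}\pi_*\omega_{Y_{\mathbb Q_p}}$ is torsion-free on $Z$. Thus $g$ is a nonzerodivisor on $\mathcal E_0$, and we may invert $g$.

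The modules $H^j(P_0)_g$ are projective over $S=\mathcal O(Z_g)\otimes_AA_C$. This ring is a regular Jacobson quotient of $A_C[1/g]$, of codimension $N-w$. Consequently
$$(\mathcal E_0)_g=\operatorname{Ext}^{N-w}\big(H^{b-w}(P_0)_g,\ A_C[1/g]\big),$$
compatibly with $u_0$. It now suffices to show, for each $s\in H^{b-w}(P_0)$, that $u_0s$ vanishes at every closed point $y$ of $\operatorname{Spec}S$.

The fibre $Y_y$ is smooth and projective over $C$. Restriction to it gives a map
$$H^{b-w}\mathrm{RH}(T,\mathcal K_Y)\to H^{b-w}(Y_y,\mathbb Q_p)\otimes C=H^{b-w}(Y_y,\widehat{\mathcal O})$$
that commutes with $e$. Over $Z_g$, we have ${}^pH^j(\mathcal K_Y)[1/p]=R^{j-w}\pi_*\mathbb Q_p[w]$. So the stalk at $y$ of the image of $e$ lies in degrees less than $b-w$, and $e$ acts as zero on the target.

By (3.2), $(u_0s)|_{Y_y}$ maps to zero in $H^{b-w}(Y_y,\widehat{\mathcal O})$. The map $H^{b-w}(Y_y,\mathcal O)\to H^{b-w}(Y_y,\widehat{\mathcal O})$ is injective, because the Hodge–Tate spectral sequence degenerates [BMS, Theorem 13.3]. Hence $u_0s$ vanishes at $y$. ∎

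### Assembling the hyperresolution

The complex $\underline R$ is filtered with $\mathrm{gr}^a\underline R=R\Gamma(Y_a,\mathcal O)[-a]$. The unit $\iota:\underline R\to\mathrm{RH}(T,\mathcal K)$ is a filtered map. Define
$$\theta=\mathrm{ed}\circ\iota:\ell^j(\underline R)\to h({}^pH^j\mathcal K),$$
and define $\theta$ in the same way on each $F^a$ and $\mathrm{gr}^a$.

**Lemma 3.4.** *The kernel of $\theta$ on $\ell^j(\underline R)$ is killed by $\varpi^{2n(n+1)}$.*

*Proof.* By Lemma 3.3, $\varpi^nV$ induces maps
$$\overline V:h(E_1^{a,b})\to\ell^b(R\Gamma(Y_a,\mathcal O))\qquad\text{with}\quad\overline V\theta=\varpi^{2n}.$$
They commute with $d_1$, because $V$ commutes with each face map and $\mathrm{ed}$ is natural and surjective.

Let $M^a$ be the intersection of $\ker\theta$ with the image of $\ell^j(F^a\underline R)$. Then $M^0=\ker\theta$ and $M^{n+1}=0$. We show that $\varpi^{2n}M^a\subseteq M^{a+1}$ by a diagram chase in the abelian category of almost modules.

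Let $\xi\in\ell^j(F^a\underline R)$ map into $\ker\theta$, and let $\bar\xi$ be its image in $\ell^j(\mathrm{gr}^a\underline R)$. Put $b=j-a$. Since $h$ is left exact, $\theta(\xi)$ lies in $h(Q)$, where
$$Q=\ker({}^pH^jF^a\mathcal K\to{}^pH^j\mathcal K).$$
The image of $Q$ in $E_1^{a,b}$ is the subobject of all eventual boundaries in (3.1). By degeneration, this is $\operatorname{im}d_1$. Thus $\theta(\bar\xi)\in h(\operatorname{im}d_1)$.

By the splitting in Lemma 3.2(b), $\theta(\bar\xi)=d_1z$ for some $z\in h(E_1^{a-1,b})$. Applying $\overline V$ gives $\varpi^{2n}\bar\xi=d_1\overline Vz$.

Let $\partial:\ell^{j-1}(\mathrm{gr}^{a-1}\underline R)\to\ell^j(F^a\underline R)$ be the connecting map. The element $\varpi^{2n}\xi-\partial\overline Vz$ dies in $\mathrm{gr}^a$, so it comes from $F^{a+1}$. It has the same image in $\ell^j(\underline R)$ as $\varpi^{2n}\xi$. ∎

*Proof of Theorem 3.1.* Put
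$$B=\big(R\otimes_A\mathfrak o\langle t_1^{\pm1/p^\infty},\dots,t_N^{\pm1/p^\infty}\rangle\big)_{\rm perfd}.$$
The perfectoidization of a finite algebra over a perfectoid ring is a perfectoid ring [BS, Theorem 10.11], so $B$ is perfectoid.

Let $\mathbb L_r$ be the direct image of $\mathbb Z_p$ under the $p^r$-th power map of $T_C$. Perfectoidization commutes with $p$-completed filtered colimits. So (RH1) and (RH2) give
$$H^{j+1}_{\mathfrak m}(B)=\varinjlim_r h^j(\mathcal K\otimes\mathbb L_r).$$
Both $\mathbb L_r$ and $\mathbb L_r/\mathbb Z_p$ are local systems of free modules, so tensoring with them is t-exact. Hence ${}^pH^j\mathcal K\to{}^pH^j(\mathcal K\otimes\mathbb L_r)$ is injective, and it remains injective after applying $h$. By naturality of the edge map, $\mathrm{ed}$ kills the kernel of $h^j(\mathcal K)\to H^{j+1}_{\mathfrak m}(B)$.

Suppose that $\xi\in H^{j+1}_{\mathfrak m}(R)$ dies in $H^{j+1}_{\mathfrak m}(B)$, and let $\underline\xi$ be its image in $H^{j+1}_{\mathfrak m}(\underline R)$. Then $\theta(\underline\xi\otimes1)$ is almost zero. By Lemma 3.4, so is $\varpi^{2n(n+1)}(\underline\xi\otimes1)$. Since $2n(n+1)<p-1$, Lemma 2.1 gives $\underline\xi=0$. ∎

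## 4. Proof of Theorem A

The affine line over $\mathbb Z$ is covered by the two tori $\{t\ne0\}$ and $\{t\ne1\}$. So $X$ has a finite open cover by closed subschemes of tori. We may therefore assume that $X=\operatorname{Spec}R$, with $R$ a quotient of $A$.

If $B$ is a perfectoid $R$-algebra, then the $p$-completion of $B_{\mathfrak m}$ is a perfectoid $R_{\mathfrak m}$-algebra. Passing to it changes neither local cohomology at $\mathfrak m$ nor tensor products with $\mathfrak m$-power torsion modules.

**(1)** The map $R\to\underline R$ is an isomorphism over $\mathbb Q$, hence after inverting an integer. Apply Theorem 3.1.

**(2)** We may assume that $R$ is a normal domain, flat over $\Lambda$. We first work over $\mathbb Q$ and drop the subscript. After passing to a finite open cover, we have $r(K_X+\Delta)\sim0$ for some $r\ge2$.

We may also assume that $\lfloor\Delta\rfloor=0$. To see this, take a finite-dimensional linear system in $|-rK_X|$ that contains $r\Delta$ and has no base points on the smooth locus. Replace $r\Delta$ by a general member, which is reduced. On a log resolution of the linear system, the fixed part of the crepant boundary has coefficients at most $1$, by comparison with the original pair. The moving part is $1/r$ times a general member of a free system. So the new pair is log canonical.

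Choose a rational $n$-form $\eta$ with divisor $K_X$, and write $r(K_X+\Delta)=\operatorname{div}u$. Let $f:X'=\operatorname{Spec}R'\to X$ be the normalization of $X$ in a field generated by a root $z$ of $z^r=u$. Since $\operatorname{div}z=f^*(K_X+\Delta)$, there is an $R$-linear map
$$\alpha:\omega_R\to R',\qquad s\eta\mapsto sz .$$

Let $\mu:Y\to X'$ be a log resolution that is an isomorphism over the smooth locus, with reduced exceptional divisor $E$. The form $\omega=f^*\eta/z$ has divisor $K_Y-(f\mu)^*(K_X+\Delta)$ on $Y$. Under a finite cover, log discrepancies are multiplied by ramification indices [KM, proof of Proposition 5.20]. So the coefficients of this divisor are integers $\ge-1$. Because $\lfloor\Delta\rfloor=0$, they are $\ge0$ on nonexceptional divisors. Thus $\omega\in\mu_*\omega_Y(E)$.

Let $\mathbb D$ denote Grothendieck duality. For a normal variety $X'$, one has
$$H^{-n}(\mathbb D\,\underline\Omega^0_{X'})=\mu_*\omega_Y(E)\subseteq\omega_{X'}$$
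by [KSS, Theorem 3.8]. The dual of $\alpha$ sends $\omega$ to the endomorphism
$$s\eta\mapsto\operatorname{Tr}(sz\,\omega)=(\deg f)\,s\eta,$$
which generates $\operatorname{End}(\omega_R)=R$. Therefore, over $\mathbb Q$, the composite $\omega_R\to R'\to\underline{R'}$ induces a surjection on $\operatorname{Ext}_A^{N-n}(-,A)$.

Now spread out $R'$ and $\alpha$. The surjectivity persists after inverting an integer. By local duality, for $p\gg0$ and every maximal ideal $\mathfrak m\ni p$, the map
$$H^{n+1}_{\mathfrak m}(\omega_R)\to H^{n+1}_{\mathfrak m}(\underline{R'})$$
is injective. Let $B$ be given by Theorem 3.1 for $R'$. Then $H^{n+1}_{\mathfrak m}(\omega_R)\to H^{n+1}_{\mathfrak m}(B)$ is injective.

Since $R_{\mathfrak m}$ is normal of dimension $n+1$, the module $I=H^{n+1}_{\mathfrak m}(\omega_R)$ is the injective hull of its residue field. Our injection factors as
$$I\to I\otimes_RB=H^{n+1}_{\mathfrak m}(\omega_R\otimes_RB)\to H^{n+1}_{\mathfrak m}(B).$$
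Thus $I\to I\otimes_RB$ is injective. This means that $R_{\mathfrak m}$ is pure in the $p$-completion of $B_{\mathfrak m}$. ∎

## 5. Adjoint sections and test ideals

### Proof of Theorem C

Put $R=H^0(Y,\mathcal O_Y)$ and $X=\operatorname{Spec}R$. We may replace $Y'$ by any alteration dominating it. In particular, we may assume that $p^\epsilon\in H^0(Y',\mathcal O)$.

*Step 1: $H=D$ is an effective ample divisor, smooth over $W$.* The trace is surjective after inverting $p$, since $\operatorname{Tr}f^*\omega=(\deg f)\,\omega$. By duality, it remains to show that
$$p^\epsilon f^*:H^{n+1}_{\mathfrak m}R\Gamma(Y,\mathcal O(-D))\to H^{n+1}_{\mathfrak m}R\Gamma(Y',\mathcal O(-f^*D))\tag{5.1}$$
is injective for every maximal ideal $\mathfrak m\ni p$ of $R$.

Let $\mathcal I$ be the fibre of $\mathcal P_Y\to\mathcal P_D$. By naturality, the maps $V$ for $Y$ and $D$ extend to a morphism of triangles. This gives a map $\mathcal I\to\mathcal O_{\mathfrak Y}(-D)$. Its composite with the natural map $\mathcal O_{\mathfrak Y}(-D)\to\mathcal I$ is an endomorphism of a sheaf, compatible with $\varpi^n$ on $\mathcal O_{\mathfrak Y}$. So this composite is $\varpi^n$.

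Let $U=(Y\setminus D)_C$, and let $a:U\to X_C$ be the structure map. By (RH2), $R\Gamma(\mathfrak Y,\mathcal I)=\mathrm{RH}(X,Ra_!\mathbb Z_p)$. Hence $\varpi^n$ kills the kernel of
$$H^{n+1}_{\mathfrak m}R\Gamma(Y,\mathcal O(-D))\otimes_W\mathfrak o\to h^n(Ra_!\mathbb Z_p).\tag{5.2}$$

Choose a dense affine open $u:U_0\hookrightarrow U$ over which $f$ is finite étale. On $U$, put $L=Ru_*u^*Rf_*\mathbb Z_p$. The map $\mathbb F_p[n]\to(L/p)[n]$ is a map of perverse sheaves that is injective on $U_0$. It is therefore injective: since $U$ is smooth, $\mathbb F_p[n]$ has no nonzero perverse subsheaf supported outside $U_0$. So the cone of $\mathbb Z_p\to L$ lies in $D^{\ge n}$.

The map $a$ is affine because $D$ is ample. By Artin vanishing [BBD, 4.1.2], $Ra_!$ preserves $D^{\ge n}$. So (2.1) shows that $h^n(Ra_!\mathbb Z_p)\to h^n(Ra_!L)$ is injective. Its first factor
$$h^n(Ra_!\mathbb Z_p)\to h^n(Ra_!Rf_*\mathbb Z_p)\tag{5.3}$$
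is then injective too.

By (RH2), $\mathrm{RH}(X,Ra_!Rf_*\mathbb Z_p)$ is the fibre of $\mathrm{RH}(Y',\mathbb Z_p)\to\mathrm{RH}(f^{-1}D,\mathbb Z_p)$. Thus the composite of (5.2) and (5.3) factors through the coherent pullback $f^*$. On each component of $Y'_C$, the function $p^\epsilon$ is a constant of valuation $\epsilon$.

It follows that if $\xi$ is in the kernel of (5.1), then $\xi\otimes1$ is almost killed by a scalar of valuation $\epsilon+\frac n{p-1}<1$. Lemma 2.1 gives $\xi=0$.

*Step 2: the general case.* By faithfully flat base change, working on each component, we may assume that $k$ is algebraically closed. Decrease the nonintegral coefficients of $H$ slightly, so that their denominators are prime to $p$. This preserves ampleness and $\lceil H\rceil$, and it only shrinks the source of the trace.

Bertini's theorem holds over $W$. Indeed, the lifts of a dense open set of hyperplanes over $k$ are Zariski dense among the hyperplanes over $W[1/p]$, so one can impose transversality on both fibres. Kawamata's covering construction [EV, 3.19] therefore applies. It gives a finite cover $\rho:Y_1\to Y$ of degree prime to $p$, with $Y_1$ smooth over $W$ and $\rho^*H$ integral.

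Take a further cyclic cover of degree $r$ along a smooth member of $|r\rho^*H|$, where $r\gg0$ and $p\nmid r$. We may then assume that $\rho^*H$ is linearly equivalent to an effective divisor that is smooth over $W$.

The inclusion $\mathcal O_Y(-\lceil H\rceil)\to\rho_*\mathcal O_{Y_1}(-\rho^*H)$ is split by the normalized field trace. Dually,
$$H^0(Y_1,K_{Y_1}+\rho^*H)\to H^0(Y,K_Y+\lceil H\rceil)$$
is surjective. Enlarge $Y'$ so that it dominates $Y_1$, and apply Step 1 to $Y_1$. ∎

### Proof of Theorem B

We may assume that $X$ is affine and integral. Put $n=\dim X_{\mathbb Q}$. Choose $g\ne0$ such that $X_g$ is smooth and disjoint from $\operatorname{Supp}\Delta\cup V(\mathfrak a)$. After inverting an integer, there is a projective morphism $\pi:Y\to X$, an isomorphism over $X_g$, such that:

* $Y$ is smooth over $\Lambda$, and $\Sigma=\pi^{-1}V(g)_{\rm red}$ is a relative snc divisor;
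* $\mathfrak a\mathcal O_Y=\mathcal O_Y(-F)$ for a divisor $F$;
* $-E$ is ample for some effective divisor $E$ supported on $\Sigma$.

These choices do not depend on $t$. Let $p\ge n+2$ be any prime that is not invertible in $\Lambda$. Base change to $\mathbb Z_p$ and work on each component.

Put $\Theta=\pi^*(K_X+\Delta)+tF$, so that $\mathcal J=H^0(Y,K_Y+\lceil-\Theta\rceil)$. By [B+2, §1.3],
$$\tau=\operatorname{Tr}\,H^0\big(Y',K_{Y'}-f^*(\Theta+\epsilon\operatorname{div}(pg))\big)$$
for $0<\epsilon\ll1$ and every sufficiently large alteration $f:Y'\to Y$. In particular, $\tau\subseteq\mathcal J$.

The divisor $H=-\Theta-\epsilon(\operatorname{div}g+E)$ is ample, since $X$ is affine and $\mathcal O(-F)$ is globally generated. Its fractional part is supported on $\Sigma$. For small $\epsilon$ we have $\lceil H\rceil=\lceil-\Theta\rceil$. Moreover,
$$H-\epsilon\operatorname{div}p\le-\Theta-\epsilon\operatorname{div}(pg).$$
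Theorem C therefore gives $\mathcal J\subseteq\tau$.

For the last assertion, let $R=\mathbb Z_p[[x_1,\dots,x_n]]$. The plus-pure threshold is the supremum of those $t$ for which $f^t:R\to R^+$ is pure. For $p\gg0$, each component of $\Sigma$ whose image misses the origin over $\mathbb Q$ also misses it modulo $p$. So $\mathcal J(f^t)R=R$ exactly when $t<\operatorname{lct}_0(f)$.

For such $t$, we get $\tau(f^t)R=R$. By [B+2, Theorem B, Unification], the map $f^t:R\to B$ is then pure for a big Cohen–Macaulay $R^+$-algebra $B$. Hence $f^t:R\to R^+$ is pure. Conversely, purity of this map implies that $(R,f^t)$ is klt [B+3, §6]. ∎

## 6. Proof of Corollary D

**(1)** Apply Theorem C with $H=-(K_Y+\Delta)$ and $\epsilon=0$. Then $K_Y+\lceil H\rceil=0$. For every finite normal cover $f$, a section with trace $1$ is, by duality, a splitting of $\mathcal O_Y\to f_*\mathcal O_{Y'}(\lfloor f^*\Delta\rfloor)$. This is the definition of global $+$-regularity.

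**(2)** By definition [IY], we need an affine map $Z\to Y$ such that the $p$-completion of $Z$ is perfectoid and $\mathcal O_Y\to\mathcal O_Z$ is a filtered colimit of split maps.

Shrink $S$ so that it is affine and $K_Y$ is torsion. Let $R=\bigoplus_{j\ge0}R_j$ be the section ring of a sufficiently ample line bundle. Then $R_{\mathbb Q}$ is log canonical, since the blowup of the vertex is smooth, with smooth zero section $E$ and $K+E\sim_{\mathbb Q}0$.

Let $s$ be a closed point of large residue characteristic, and let $\mathfrak m$ be the vertex over $s$. Theorem A gives a pure map $R_{\mathfrak m}\to B$ with $B$ perfectoid. Replace $S$ by $\operatorname{Spec}\mathcal O_{S,s}$. Let $U\subset\operatorname{Spec}R_{\mathfrak m}$ and $Z\subset\operatorname{Spec}B$ be the complements of $V(R_+)$.

The maps $Z\to U\to Y$ are affine, and the $p$-completion of $Z$ is perfectoid. By purity, $\mathcal O_U\to\mathcal O_Z$ is a filtered colimit of split maps. Finally, $\mathcal O_Y\to\mathcal O_U$ splits: use the inclusion $R_{\mathfrak m}\subset\prod_jR_j$ and take the degree zero part on each chart $D_+(x)$. So $Z\to Y$ has the required properties.

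**(3)** Let $D$ be half the sum of five distinct rational points of $\mathbb P^1_{\mathbb Q}$. The ring $\bigoplus_{j\ge0}H^0(\mathbb P^1,\lfloor jD\rfloor)$ is a rational surface singularity, since $H^1(\mathbb P^1,\lfloor jD\rfloor)=0$ for $j\ge0$. In particular, it is $\mathbb Q$-Gorenstein. It is not log canonical, since $\deg(K_{\mathbb P^1}+D)>0$.

For $p\gg0$, it has a normal $\mathbb Q$-Gorenstein model $R$ over $\mathbb Z_p$, with a resolution $Y$ that is smooth over $\mathbb Z_p$ and satisfies $R\Gamma(Y,\mathcal O)=R$. Let $\mathfrak m$ be the closed point of the vertex. By [B+1, Theorem C], $R_{\mathfrak m}$ is not perfectoid pure.

On the other hand, Proposition 2.2 gives honest $R$-linear maps
$$R\to R_{\rm perfd}\to\mathrm{RH}(Y,\mathbb Z_p)\to R\,\widehat\otimes\,\mathfrak o$$
whose composite is multiplication by a scalar of valuation less than $1$. Let $I$ be the injective hull of $R/\mathfrak m$. By Lemma 2.1, the map $I\to H^0(I\otimes^{\mathbf L}_RR_{\rm perfd})$ is injective. Perfectoidization commutes with localization up to $p$-completion. So the purity criterion of [B+1, §2.1] shows that $R_{\mathfrak m}$ is lim-perfectoid pure. ∎

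## References

* [BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).
* [BD] *Birational descent of perfectoid purity*, arXiv:2612.10164.
* [Bh] B. Bhatt, *Cohen–Macaulayness of absolute integral closures*, arXiv:2008.08070.
* [B+1] B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron, J. Witaszek, *Perfectoid pure singularities*, arXiv:2409.17965.
* [B+2] The same authors, *Test ideals in mixed characteristic: a unified theory up to perturbation*, arXiv:2401.00615.
* [B+3] The same authors, *Globally +-regular varieties and the minimal model program for threefolds in mixed characteristic*, Publ. Math. IHÉS 138 (2023).
* [BMS] B. Bhatt, M. Morrow, P. Scholze, *Integral p-adic Hodge theory*, Publ. Math. IHÉS 128 (2018).
* [BS] B. Bhatt, P. Scholze, *Prisms and prismatic cohomology*, Ann. of Math. 196 (2022).
* [BST] B. Bhatt, K. Schwede, S. Takagi, *The weak ordinarity conjecture and F-singularities*, Adv. Stud. Pure Math. 74 (2017).
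* [De] P. Deligne, *Décompositions dans la catégorie dérivée*, in *Motives*, Proc. Sympos. Pure Math. 55 (1994).
* [DI] P. Deligne, L. Illusie, *Relèvements modulo $p^2$ et décomposition du complexe de de Rham*, Invent. Math. 89 (1987).
* [EV] H. Esnault, E. Viehweg, *Lectures on vanishing theorems*, Birkhäuser, 1992.
* [GNPP] F. Guillén, V. Navarro Aznar, P. Pascual Gainza, F. Puerta, *Hyperrésolutions cubiques et descente cohomologique*, Lecture Notes in Math. 1335 (1988).
* [HY] N. Hara, K. Yoshida, *A generalization of tight closure and multiplier ideals*, Trans. Amer. Math. Soc. 355 (2003).
* [IY] R. Ishizuka, S. Yoshikawa, *A local-global correspondence for perfectoid purity*, arXiv:2604.25265.
* [KM] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge, 1998.
* [Ko] J. Kollár, *Higher direct images of dualizing sheaves I*, Ann. of Math. 123 (1986).
* [KSS] S. Kovács, K. Schwede, K. Smith, *The canonical sheaf of Du Bois singularities*, Adv. Math. 224 (2010).
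* [MS] M. Mustaţă, V. Srinivas, *Ordinary varieties and the comparison between multiplier ideals and test ideals*, Nagoya Math. J. 204 (2011).
* [On] H. Onuki, *Global +-regularity of regular del Pezzo surfaces in mixed characteristic*, arXiv:2601.15270.
* [Tak] S. Takagi, *Adjoint ideals and a correspondence between log canonicity and F-purity*, Algebra Number Theory 7 (2013).
* [Tat] J. Tate, *p-divisible groups*, Proc. Conf. Local Fields, Springer, 1967.
* [U] *Uniform comparison of multiplier and test ideals for polynomials with affinely independent support*, arXiv:2611.05914.
* [Ya] T. Yamaguchi, *BCM-regularity of diagonal hypersurfaces and plus-pure thresholds in mixed characteristic*, arXiv:2605.22419.
* [Yo] S. Yoshikawa, *Perfectoid splitting and global +-regularity for smooth hypersurfaces*, arXiv:2604.27270.
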